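\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\la}{\lambda}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\begin{center}
{\LARGE Eigenstate thermalization and the complete generalized Gibbs ensemble for the massive spin-1/2 XXZ chain}
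\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove generalized eigenstate thermalization for the XXZ chain with anisotropy $\Delta>1$: the local and quasi-local charges of an eigenstate determine all its local expectation values in the thermodynamic limit. We deduce that the diagonal ensemble of any periodic product state converges to the complete generalized Gibbs ensemble. The proof rests on the quadratic equations of the separation of variables and on their linearization. It uses neither Bethe roots nor the string hypothesis.
\end{abstract}

\section{Introduction}

An isolated quantum system started far from equilibrium is expected to retain, at the level of local observables, only the values of its conserved quantities. For an integrable system the resulting stationary state is called the generalized Gibbs ensemble (GGE) \cite{RDYO}. The mechanism proposed for it is \emph{generalized eigenstate thermalization}: eigenstates with the same charge densities should be locally indistinguishable \cite{CCR,CE}.

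The XXZ chain with $\Delta>1$ has been the main interacting test of this picture. Quench action computations for the N\'eel and dimer states \cite{Wou,Poz14} showed that the ensemble built from the local charges alone \cite{FE} is incorrect. After the discovery of the quasi-local charges \cite{IMP}, it was conjectured in \cite{Ili} that the charges of all the fused transfer matrices give the complete ensemble; see also \cite{IQDB}. The arguments for this conjecture assume the string hypothesis. They also assume that local observables depend only on the string densities, and a formula for this dependence was conjectured in \cite{MP}.

Rigorous results are of a different kind. Relaxation to a GGE is known for quadratic Hamiltonians \cite{GEF,MS}. For general chains there is a conditional theorem in terms of abstract pseudolocal charges \cite{Doy}. There are also weak forms of eigenstate thermalization, which concern most of the eigenstates \cite{BKL,Mori}. These do not suffice for a quench, since the initial state may be supported on the exceptional ones. To our knowledge, neither eigenstate thermalization nor the conjecture of \cite{Ili} has been proved for the XXZ chain at any $\Delta\neq0$.

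The main obstacle is the lack of control over the Bethe roots of an arbitrary eigenstate. The separation of variables (SOV) \cite{Skl} offers a way around it. Faldella, Kitanine and Niccoli \cite{FKN} used it to solve the open chain with the most general boundary terms, for which it produces no polynomial $Q$ function. They replaced the Bethe equations by a system of quadratic equations for the eigenvalue itself, and expressed scalar products as determinants built from its solutions; see also \cite{Nic,CYSW}. We apply this idea to the closed chain. We never introduce Bethe roots, and we characterize correlation functions as solutions of the \emph{linearized} quadratic equations.

The proof has an algebraic part and an analytic part. The first reduces all local observables to three functions. This factorization was discovered in \cite{BJMST,JMS}, where it is proved in the presence of a generic disorder parameter. The form with three functions and no disorder parameter was proposed in \cite{BGKS}, and for excited states in \cite{Poz17}; see \cite{Fuk} for recent related work. We prove the version we need, borrowing the adjoint monodromy matrix and its Baxter equation from \cite{BJMST} and the discrete functional equation from \cite{JMS,AK}. The analytic part shows that the three functions are fixed by the charges. It takes from \cite{KP,IQDB} the view of zeros of the fused eigenvalues as holes, and from \cite{Poz20} the view of two-point functions as variations of eigenvalues. The key point is that the linearized equations become a Laplace equation on the set of zeros, for which a Liouville theorem holds.

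Two restrictions should be mentioned. First, we assume that the fused eigenvalues have extensively many zeros in the physical strip, and we prove that this holds after any quench from a periodic product state. Second, if the transfer matrix has degenerate eigenvalues, we use the eigenbasis selected by a generic deformation. For all but finitely many boundary twists there is no such degeneracy within a spin sector. Throughout, the long time limit is taken before the thermodynamic limit.

Section 2 introduces the transfer matrices, the charges and the quadratic equations. Section 3 locates the zeros of the eigenvalues, and Section 4 proves the factorization. The main theorem is stated and proved in Section 5, and applied to quenches in Section 6. The appendix shows that the spectrum is simple for a generic twist.

\section{Yang-Baxter algebra and the twisted XXZ chain}

We fix $\eta>0$, so that $\Delta=\cosh\eta>1$, and consider
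\begin{equation}\label{H}
H=\sum_{n=1}^{L}\big(\sigma^x_n\sigma^x_{n+1}+\sigma^y_n\sigma^y_{n+1}+\Delta\,\sigma^z_n\sigma^z_{n+1}\big),\qquad
\sigma^\alpha_{L+1}=\kappa^{\sigma^z_1}\sigma^\alpha_1\kappa^{-\sigma^z_1},
\end{equation}
with $|\kappa|=1$. The periodic chain is $\kappa=1$. The $R$-matrix, monodromy matrix and transfer matrix are
\begin{equation}
R(\la)=\begin{pmatrix}\sinh(\la+\eta)&0&0&0\\0&\sinh\la&\sinh\eta&0\\0&\sinh\eta&\sinh\la&0\\0&0&0&\sinh(\la+\eta)\end{pmatrix},
\end{equation}
\begin{equation}
M_a(\la)=\kappa^{\sigma^z_a}R_{aL}(\la-\xi_L)\cdots R_{a1}(\la-\xi_1),\qquad \cT(\la)=\tr_aM_a(\la).
\end{equation}
They satisfy
\begin{equation}\label{RTT}
R_{ab}(\la-\mu)M_a(\la)M_b(\mu)=M_b(\mu)M_a(\la)R_{ab}(\la-\mu).
\end{equation}
The inhomogeneities $\xi_n$ are purely imaginary, so that $\cT(\la)^\dagger=(-1)^L\cT(-\bar\la-\eta)$ and the commuting family $\cT(\la)$ is normal. By an \emph{eigenstate} $\ket\tau$ we mean a unit joint eigenvector of this family and of the total spin. Its eigenvalue is denoted by $\tau(\la)$.

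We set $\xi=0$ everywhere except in Sections 2.2, 2.3 and 4. Then $\cT(0)$ is a multiple of the twisted shift and $H=2\sinh\eta\,\cT'(0)\cT(0)^{-1}-L\Delta$.

\subsection{Fused transfer matrices and conserved charges}

Let $V_s$, $s\geq0$, have the orthonormal basis $\ket k$, $k=-\frac s2,\dots,\frac s2$. Put $S^z\ket k=k\ket k$ and $S^\pm\ket k=([\frac s2\mp k][\frac s2\pm k+1])^{1/2}\ket{k\pm1}$, where $[x]=\sinh(\eta x)/\sinh\eta$. The Lax operator on $V_s\otimes\C^2$ is
\begin{equation}
\cL_s(u)=\begin{pmatrix}\sinh(u+\eta S^z)&\sinh\eta\;S^-\\ \sinh\eta\;S^+&\sinh(u-\eta S^z)\end{pmatrix},\qquad \cL_1(\la+\tfrac\eta2)=R(\la).
\end{equation}
Write $E_s(u)=\sinh(\frac{s+1}2\eta+u)\sinh(\frac{s+1}2\eta-u)$ and $C\ket k=(-1)^{s/2-k}\ket{-k}$. A direct computation gives
\begin{equation}\label{unit}
\cL_s(\tfrac\eta2+y)\cL_s(\tfrac\eta2-y)=E_s(y),\quad \cL_s(u)^\dagger=\cL_s(\bar u),\quad \cL_s(u)^{t}=-C\cL_s(-u)C^{-1},
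\end{equation}
where $t$ is the transposition in $V_s$. We use the standard fusion rules.

\begin{proposition}[\cite{KR,CP,KNS}]\label{fusion}
Let $s\geq1$. The following products, taken on a common site, are block triangular in a suitable weight basis of the auxiliary space. This basis is independent of $u$ and can be chosen locally smooth in $\eta$.

(a) $\cL_s(u+\frac\eta2)\cL_s(u-\frac\eta2)$, with diagonal blocks $-E_s(u)$ and $\cL_{s+1}(u)\cL_{s-1}(u)$.

(b) $\cL_s(u+\frac\eta2)\cL_1(u-\frac{s\eta}2)$, with diagonal blocks proportional to $\cL_{s+1}(u)$ and $\cL_{s-1}(u+\eta)$.
\end{proposition}

For $|\Re u|<(s+2)\eta/2$ define
\begin{equation}\label{nu}
\log\nu_s(u)=\frac{(s+1)\eta}2-\log2-\sum_{k\geq1}\frac{e^{-k(s+1)\eta}\cosh2ku}{k\cosh k\eta}.
\end{equation}
Then $\nu_s(u+\frac\eta2)\nu_s(u-\frac\eta2)=E_s(u)$, and for $s\ge1$ this also equals $\nu_{s+1}(u)\nu_{s-1}(u)$. We put
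\begin{equation}
\hat\cL_s=\frac{\cL_s}{i\nu_s},\qquad \mathsf M_s(u)=\kappa^{2S^z}\hat\cL_{s,L}(u)\cdots\hat\cL_{s,1}(u),\qquad \mathsf T_s(u)=\tr_{V_s}\mathsf M_s(u).
\end{equation}
By Proposition \ref{fusion}(b), every eigenstate is an eigenvector of $\mathsf T_s(u)$. We denote the eigenvalue by $T_s(u)$. The \emph{physical strip} is $\cS=\{|\Re u|\leq\eta/2\}$.

\begin{proposition}\label{basic}
We have $T_s(u+i\pi)=(-1)^LT_s(u)$, $\overline{T_s(u)}=T_s(-\bar u)$ and, for $s\geq1$,
\begin{equation}\label{Tsys}
T_s(u+\tfrac\eta2)\,T_s(u-\tfrac\eta2)=1+Y_s(u),\qquad Y_s=T_{s+1}T_{s-1}.
\end{equation}
The entries of $\mathsf M_s$ have norm at most one on $\partial\cS$, and $|T_s|\leq s+1$ in $\cS$.
\end{proposition}

\begin{proof}
Equation \eqref{Tsys} is the trace of Proposition \ref{fusion}(a). By \eqref{unit}, $\mathsf M_s(u)$ is unitary for $\Re u=\eta/2$. Moreover, the adjoints of its entries are, up to phases, entries of $\mathsf M_s(-\bar u)$. This gives the conjugation rule and the bound on $\partial\cS$. The periodicity is immediate, and the maximum principle gives the bound in $\cS$.
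\end{proof}

The \emph{charges} are the magnetization $L^{-1}\sum_n\sigma^z_n$ and the operators
\begin{equation}
Q_s(\theta)=\frac1L\,\mathsf T_s(\tfrac\eta2+i\theta)^\dagger\,\mathsf T_s'(\tfrac\eta2+i\theta),\qquad s\geq1,\quad\theta\in\R.
\end{equation}
Up to normalization, these are the densities of the charges of \cite{IMP,Ili}. For each $s$ they are bounded uniformly in $L$, because $\mathsf T_s'$ is a sum of $L$ bounded terms.

\subsection{Quadratic equations and admissible eigenstates}

Let $\ket{\mathsf s}=\ket{\uparrow\downarrow}-\ket{\downarrow\uparrow}$ and $d(\la)=\prod_n\sinh(\la-\xi_n+\eta)\sinh(\la-\xi_n-\eta)$. The quantum determinant relations read
\begin{equation}\label{qdet}
M_a(\la)M_b(\la-\eta)\ket{\mathsf s}=d(\la)\ket{\mathsf s},\qquad \bra{\mathsf s}M_a(\la-\eta)M_b(\la)=d(\la)\bra{\mathsf s}.
\end{equation}
The action of $R_{an}(\la)R_{bn}(\la-\eta)$ on $(\C^2\otimes\C^2)/\C\ket{\mathsf s}$ vanishes for $\la\in i\pi\Z$. Therefore
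\begin{equation}\label{image}
M_a(\la)M_b(\la-\eta)\ \text{ has its image in }\C\ket{\mathsf s}\quad\text{for }\la\in\Xi:=\bigcup_n(\xi_n+i\pi\Z).
\end{equation}
Taking the trace, we get the quadratic equations
\begin{equation}\label{quad}
\tau(\xi_n)\,\tau(\xi_n-\eta)=d(\xi_n)\neq0,\qquad n=1,\dots,L.
\end{equation}
Here $e^{L\la}\tau(\la)$ is a polynomial of degree at most $L$ in $z=e^{2\la}$, and its constant term is fixed by the total spin. The linearization of \eqref{quad} is thus
\begin{equation}\label{lin}
F(\xi_n)\tau(\xi_n-\eta)+\tau(\xi_n)F(\xi_n-\eta)=0,\qquad e^{L\la}F(\la)\in\operatorname{span}(z,\dots,z^L).
\end{equation}
Its matrix has the same structure as the scalar product matrix of \cite{FKN}. We call an eigenstate \emph{nondegenerate} if \eqref{lin} implies $F=0$.

\begin{proposition}\label{generic}
For a dense set of $(\kappa,\xi)\in U(1)\times(i\R)^L$, all eigenstates are nondegenerate.
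\end{proposition}

\begin{proof}
The product of the determinants of \eqref{lin} over all eigenvalues is a Laurent polynomial in $\kappa$ and the $e^{\xi_n}$. It suffices to show that it is nonzero. As $\kappa\to\infty$, $\kappa^{-1}\cT(\la)$ tends to a triangular matrix with diagonal entries $\prod_n\sinh(\la-\xi_n+h_n\eta)$, $h\in\{0,1\}^L$. For such a function and generic $\xi$, \eqref{lin} says that $F(\xi_n-h_n\eta)=0$ for all $n$. Hence $F=0$.
\end{proof}

An eigenstate of the homogeneous chain is \emph{admissible} if it is a limit of nondegenerate eigenstates as the parameters tend to $(\kappa,0)$. By compactness, for every $L$ and $\kappa$ there is an orthonormal basis of admissible eigenstates. An eigenstate whose eigenvalue is simple in its spin sector is admissible. For all but finitely many $\kappa$, this applies to every eigenstate (Proposition \ref{simple}).

\subsection{Density matrices}

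For $O\in\End((\C^2)^{\otimes m})$ we set
\begin{equation}
D_m(\mu_1,\dots,\mu_m)[O]=\frac{\bra\tau\tr_{1\dots m}\big(M_1(\mu_1)\cdots M_m(\mu_m)\,O\big)\ket\tau}{\tau(\mu_1)\cdots\tau(\mu_m)},
\end{equation}
where the indices label auxiliary spaces, and $D_0[1]=1$. For $\xi=0$, the operator $\tr_a(M_a(0)O_a)\cT(0)^{-1}$ is $O$ acting on the first site \cite{KMT}. Hence, for $m\leq L$, $D_m(0,\dots,0)[O]$ is the expectation value of $O$ placed on the sites $1,\dots,m$.

\begin{lemma}\label{bounded}
Let $\xi=0$. There is a neighbourhood of the origin, depending only on $\eta$, in which $D_1$ and $D_2$ are holomorphic and bounded uniformly over all large $L$, all twists and all eigenstates.
\end{lemma}

\begin{proof}
Decompose $\C^2\otimes\C^2$ into singlet and triplet. Then
\[
\frac{R_{an}(\la)R_{bn}(\la-\eta)}{\sinh(\la+\eta)\sinh(\la-\eta)}=\begin{pmatrix}1&\beta_n\\0&\gamma_n\end{pmatrix},
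\]
with $\|\gamma_n\|\leq1/2$ for small $\la$. Summing a geometric series, we see that $M_a(\la)M_b(\la-\eta)/d(\la)$ is bounded and that $\tau(\la)\tau(\la-\eta)/d(\la)=1+O(2^{-L})$. Taking the trace over $b$, we find that the entries of $M_a(\la)\ket\tau/\tau(\la)$ are bounded vectors. The product in the opposite order bounds $\bra\tau M_a(\mu)/\tau(\mu)$ in the same way. The Cauchy-Schwarz inequality completes the proof.
\end{proof}

\section{Zeros of the transfer matrix eigenvalues}

We call the zeros $u_h$ of $T_s$ in $\cS$ the \emph{holes} of level $s$. Let $n_s$ be their number per period $i\pi$, counted with multiplicity. Then $n_0=L$, and $n_s\leq L$ unless $T_s\equiv0$. An eigenstate is \emph{$(s,\varepsilon)$-regular} if $n_r\geq\varepsilon L$ for all $r<s$. We write
\[
X_s=\frac{T_s'}{L\,T_s},\qquad K(u)=\frac{\pi}{\eta\sin(\pi u/\eta)},\qquad J=\{\tfrac\eta4\leq\Re u\leq\tfrac{3\eta}4\}.
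\]

We shall use the following Cauchy formula. Let $F$ be meromorphic near the strip $-\frac\eta8\leq\Re u\leq\frac{7\eta}8$, with only simple poles $u_h$, all lying in $|\Re u|<\frac\eta{16}$. Suppose that $F(u+i\pi)-F(u)$ is $i\pi$-periodic. Since $K(u-\eta)=-K(u)$ and $K$ decays exponentially in the imaginary direction, we have for $u\in J$
\begin{equation}\label{cauchy}
F(u)=\sum_h K(u-u_h)\Res_{u_h}F+\int_{\Re v=\frac{7\eta}8}\big(F(v)+F(v-\eta)\big)K(v-u)\frac{dv}{2\pi i}.
\end{equation}

\begin{proposition}\label{zeros}
Fix $s\geq1$ and $\varepsilon>0$. There is $c>0$ such that the following holds for $0\le r\leq s$, uniformly over $(s,\varepsilon)$-regular eigenstates with $L$ large.

(i) $T_r$ has no zeros with $\frac\eta{16}\leq|\Re u|\leq\frac{15\eta}{16}$, and $|T_r|=1+O(e^{-cL})$ on $\partial\cS$.

(ii) $X_r(u)=L^{-1}\sum_hK(u-u_h)+O(e^{-cL})$ on $J$, the sum running over the holes of level $r$.

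(iii) If $r<s$, then $T_r=O(e^{-cL})$ for $|\Re u|\leq\frac{7\eta}{16}$.
\end{proposition}

\begin{proof}
We have $T_0=b^L$ with $b(u)=\sinh u/(i\nu_0(u))$ and $b(u+\frac\eta2)b(u-\frac\eta2)=1$. So (i) and (ii) hold for $r=0$.

Suppose (i) holds at a level $r<s$, and let $\mathcal G$ be the Green function of the annulus $\cS/i\pi\Z$. Proposition \ref{basic} gives
\[
\log|T_r(u)|\leq\log(r+1)-\sum_h\mathcal G(u,u_h),
\]
where the sum is over one period. There are at least $\varepsilon L$ terms, and $\mathcal G$ is bounded below on compact sets. This proves (iii).

Suppose (iii) holds at level $r-1$. As $|T_{r+1}|\leq r+2$, we get $Y_r=O(e^{-cL})$ for $|\Re u|\leq\frac{7\eta}{16}$. Then \eqref{Tsys} and the conjugation rule give (i). The logarithmic derivative of \eqref{Tsys} shows that $X_r(v)+X_r(v-\eta)$ is exponentially small on $\Re v=\frac{7\eta}8$. Now \eqref{cauchy} gives (ii).
\end{proof}

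\begin{proposition}\label{axis}
Let $s\geq1$. For an $(s+2,\varepsilon)$-regular eigenstate with $L$ large, the holes of level $s$ are simple and purely imaginary, $u_h=i\theta_h$. Moreover $n_s\leq\frac12(n_{s-1}+n_{s+1})+O(1)$.
\end{proposition}

\begin{proof}
The function $\Phi=\log Y_s$ is holomorphic in $J$, and $\Phi'=L(X_{s+1}+X_{s-1})$. Since $\Re K>0$ for $0<\Re u<\eta$, Proposition \ref{zeros} gives $c'L\leq\Re\Phi'\leq|\Phi'|\leq C'L$. In particular $\Phi$ is injective in $J$. Also $\Re\Phi=O(e^{-cL})$ on the line $\Re u=\eta/2$.

If $u_h$ is a hole, then so is $-\bar u_h$, and by \eqref{Tsys} both $u_h+\frac\eta2$ and $-\bar u_h+\frac\eta2$ solve $Y_s=-1$. They are therefore exponentially close to that line, and hence to each other. The corresponding values of $\Phi$ differ by $o(1)$ and by a multiple of $2\pi i$, so they are equal. Thus $u_h=-\bar u_h$. The zero is simple because $\Phi'\neq0$.

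Finally, $\operatorname{Im}\Phi$ increases along the line by $\pi(n_{s+1}+n_{s-1})+o(1)$ per period. This bounds the number of solutions of $Y_s=-1$ on it.
\end{proof}

\section{Factorization of the correlation functions}

The aim of this section is the following theorem.

\begin{theorem}\label{fact}
For every $O\in\End((\C^2)^{\otimes m})$ there is a polynomial, depending only on $O$ and $\eta$, with the following property. For any admissible eigenstate of a chain of length $L\geq m$, $\bra\tau O\ket\tau$ is the value of this polynomial at finitely many Taylor coefficients at the origin of the entries of $D_1$ and $D_2$.
\end{theorem}

We prove it by expressing $D_{m+1}$ through $D_m$, $D_{m-1}$, $D_2$ and $D_1$. Until the last step, $\ket\tau$ is a nondegenerate eigenstate of an inhomogeneous chain, and $\mu_1,\dots,\mu_m$ are generic.

\subsection{The adjoint monodromy matrix}

Let $\cE=\End((\C^2)^{\otimes m})$, and let $\cE_k$ be the subspace of operators that change the total spin by $k$. For $O\in\cE$ and $W\in\cE\otimes\End(\C^2_a)$ we abbreviate
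\[
\av O=D_m(\mu_1,\dots,\mu_m)[O],\qquad \av W_\la=D_{m+1}(\mu_1,\dots,\mu_m,\la)[W].
\]
Both vanish on operators of nonzero weight. We define
\[
\cR_a(\la)=R_{am}(\la-\mu_m)\cdots R_{a1}(\la-\mu_1),\quad \bM(\la)O=\cR_aO\cR_a^{-1},\quad \bT(\la)=\tr_a\bM(\la).
\]
For $W=\sum_iO_iw_i$ with $O_i\in\cE$ and $w_i\in\End(\C^2_a)$, we put $\bM\cdot W=\sum_i(\bM O_i)w_i$.

\begin{lemma}\label{adj}
(i) $\av O_\la=\av{\bM(\la)O}_\la=\av O$.

(ii) $\bM(\la)\cdot\bM(\la-\eta)O=\bM(\la)\bT(\la-\eta)O-O$.

(iii) For $\la\in\Xi$, we have $\av{\bM(\la)\cdot W}_\la+\av W_{\la-\eta}=\av{\tr_aW}$.
\end{lemma}

\begin{proof}
(i) In $\av O_\la$, the trace over $a$ gives a transfer matrix acting on $\ket\tau$. In $\av{\bM O}_\la$, relation \eqref{RTT} moves $M_a$ to the far left, where its trace acts on $\bra\tau$.

(ii) For any $2\times2$ matrix $w$,
\begin{equation}\label{sing}
(w_a+w_b-\tr w)\ket{\mathsf s}=0.
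\end{equation}
By \eqref{qdet}, $\cR_a(\la)\cR_b(\la-\eta)$ acts on $\ket{\mathsf s}$ as a scalar. Hence $\bM_a(\la)\bM_b(\la-\eta)O\ket{\mathsf s}=O\ket{\mathsf s}$. Moving the matrix $\bM_b$ to the space $a$ by \eqref{sing} gives (ii).

(iii) The operator $Z=\sum_i(\bM_a(\la)O_i)(w_{i,a}+w_{i,b}-\tr w_i)$ annihilates $\ket{\mathsf s}$. By \eqref{image}, the auxiliary trace of $M_1\cdots M_mM_a(\la)M_b(\la-\eta)Z$ vanishes. We take its expectation value and remove the line $b$, the line $a$, or both, as in (i). The three terms of $Z$ give the three terms of (iii), multiplied by $\tau(\la)\tau(\la-\eta)\neq0$.
\end{proof}

\subsection{The Baxter equation in the space of operators}

We say that a function is \emph{of class $\mathcal C$} if it equals $F^{(0)}(z)+\la F^{(1)}(z)$, where the $F^{(i)}$ are rational in $z=e^{2\la}$ and finite at $z=0$ and $z=\infty$.

\begin{lemma}\label{baxter}
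For any $O_0,O_1\in\cE_0$, the equation
\begin{equation}\label{TQ}
\bT(\la)q(\la)=q(\la+\eta)+q(\la-\eta)
\end{equation}
has an $\cE_0$-valued solution of class $\mathcal C$ with $q^{(i)}(0)=O_i$. Its poles are simple and lie in $\bigcup_j(\mu_j+i\pi\Z)$. Its coefficients are rational in the $e^{\mu_j}$. For generic $\la$, the map $(O_0,O_1)\mapsto(q(\la),q(\la-\eta))$ is invertible.
\end{lemma}

\begin{proof}
On $\cE_0$, $\bT$ is rational in $z$ and equals $2$ at $z=0$ and $z=\infty$. We substitute power series for $q^{(0)}$ and $q^{(1)}$ in \eqref{TQ}. The terms of order zero are free. Those of order $k\geq1$ are found recursively by dividing by $2\cosh2k\eta-2$, so the series converge near $z=0$. The last assertion follows, since $q=O_0+\la O_1+O(\la z)$ there. Equation \eqref{TQ} continues $q$ meromorphically to $\C$.

To locate the poles, define $\bT_s(\la)$ like $\bT(\la)$, with each $R(\la-\mu_j)$ replaced by $\cL_s(\la+\eta-\frac{s\eta}2-\mu_j)$. By \eqref{unit}, its poles are simple and lie at $\mu_j-\eta$ and $\mu_j+s\eta$ modulo $i\pi$. Proposition \ref{fusion}(b) gives $\bT_s(\la)\bT(\la-s\eta)=\bT_{s+1}(\la)+\bT_{s-1}(\la)$. By induction,
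\[
q(\la+\eta)=\bT_s(\la)\,q(\la-(s-1)\eta)-\bT_{s-1}(\la)\,q(\la-s\eta).
\]
For $\la$ in a compact set and $s$ large, the only singularities on the right are simple poles at $\mu_j-\eta$ modulo $i\pi$. This gives the stated poles.

As $\Re\la\to+\infty$, the companion matrix of \eqref{TQ} tends to a matrix of spectral radius one. So $q$ grows subexponentially in horizontal strips, and the $q^{(i)}$ are regular at $z=\infty$. They are thus rational, with denominator $\prod_j(z-e^{2\mu_j})$. Their numerators are determined by the first $m+1$ Taylor coefficients at $z=0$, which are rational in the $e^{\mu_j}$.
\end{proof}

For such a solution we put
\begin{equation}
W(\la)=\big(\bM(\la)q(\la)-q(\la-\eta)\big)\sigma^z_a,\qquad \Gamma(\la)=\av{W(\la)}_\la,\qquad f(\la)=\av{\tr_aW(\la)}.
\end{equation}
Lemma \ref{adj}(ii) and \eqref{TQ} give $\bM(\la)\cdot W(\la-\eta)=W(\la)$. By Lemma \ref{adj}(iii),
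\begin{equation}\label{Gam}
\Gamma(\la)+\Gamma(\la-\eta)=f(\la-\eta),\qquad\la\in\Xi.
\end{equation}
This is the system \eqref{lin} for $\tau\Gamma$, with a source. The functions $\tau\Gamma$ and $f$ have at most simple poles, located at $\mu_j$ and $\mu_j\pm\eta$ modulo $i\pi$.

\begin{lemma}\label{res}
Let $\mu=\mu_m$ and $U=\Res_\mu q$. Put $p=\av{U\sigma^z_m}$ and $c=D_{m-1}[\tr_m(U\sigma^z_m)]$. The residues at $\mu-\eta$, $\mu$, $\mu+\eta$ are, respectively,
\[
\tau\Gamma:\quad-c\,\frac{d(\mu)}{\tau(\mu)},\quad p\,\tau(\mu),\quad c\,\frac{d(\mu+\eta)}{\tau(\mu)}-p\,\tau(\mu+\eta);
\qquad\quad f:\quad p-c,\quad c,\quad-p.
\]
\end{lemma}

\begin{proof}
Let $P$ be the permutation of the spaces $a$ and $m$, and $\Pi=1-P=\ket{\mathsf s}\bra{\mathsf s}$. We have $R(0)\propto P$, $R(-\eta)\propto\Pi$ and $R(\eta)\Pi=\Pi R(\eta)=0$. Also $R(y)^{-1}\propto R(-y)$.

At $\mu-\eta$, the residue of $\bM q$ is therefore of the form $\Pi N$ with $N\in\cE$, and it satisfies $\Pi N\Pi=0$, that is, $\tr_mN=0$. Its trace over $a$ is $N$, which equals $U$ by \eqref{TQ}. So the residue is $\Pi U$, and $\tr_mU=0$. In the same way the residue of $\bM q$ at $\mu+\eta$ is $U\Pi$. The three residues of $W$ are thus
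\[
\Pi U\sigma^z_a,\qquad \cR'_m\,(PUP\,\sigma^z_a)\,\cR_m'^{-1},\qquad (U\Pi-U)\sigma^z_a=U\sigma^z_m(\Pi-1),
\]
where $\cR'_m=R_{m,m-1}(\mu-\mu_{m-1})\cdots R_{m1}(\mu-\mu_1)$.

In the first and the third we contract the singlet by \eqref{qdet}, using
\[
\bra{\mathsf s}U\sigma^z_m\ket{\mathsf s}=-\bra{\mathsf s}U\sigma^z_a\ket{\mathsf s}=\tr_m(U\sigma^z_m).
\]
In the second we remove the line $m$ by Lemma \ref{adj}(i). This gives the residues of $\tau\Gamma$.

The traces over $a$ of the three operators are $-\sigma^z_mU$, $\cR'_m\tr_m(U\sigma^z_m)\cR_m'^{-1}$ and $-U\sigma^z_m$. Since $\sigma^z_mU+U\sigma^z_m=\tr_m(U\sigma^z_m)$, we obtain the residues of $f$.
\end{proof}

Conjugation by an $R$-matrix followed by a permutation exchanges two adjacent parameters $\mu_j$ in $D_m$, $D_{m+1}$ and $\bM$ simultaneously. So the lemma applies to each $\mu_j$, after its line has been moved to the last position. We write $p_j,c_j$ for the resulting numbers, and $p_j',c_j'$ for those of the periodic solution $q^{(1)}$.

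We have $q(\la+i\pi k)=q+i\pi k\,q^{(1)}$, and the shift by $i\pi$ conjugates both $\bM$ and $(-1)^{\pm}M_a$ by $\sigma^z_a$, the sign being the one acquired by $\tau$. Hence the residues at the points shifted by $i\pi k$ are given by the same formulas with $p_j+i\pi kp_j'$ and $c_j+i\pi kc_j'$. For $\tau\Gamma$ there is an additional factor $(-1)^{kL}$.

\subsection{Proof of Theorem \ref{fact}}

Put $\varphi(\la)=D_1(\la)[\sigma^z]$. By Lemma \ref{adj}(iii) with $m=0$, we have $\varphi(\la)+\varphi(\la-\eta)=0$ on $\Xi$. Define
\[
\ell_j(y)=(p_j+p_j'y)(1+\coth y),\qquad \varrho(\la)=\sum_j\big(\ell_j(\la-\mu_j)-\ell_j(\la-\mu_j-\eta)\big),
\]
\[
\hat\Gamma=\Gamma-\varrho-\eta\av{O_1}\varphi .
\]
As $\Re\la\to-\infty$, we have $W=\eta\,O_1\sigma^z_a+O(\la e^\la)$. In the same limit $e^{L\la}M_a(\la)$ tends to a diagonal matrix whose entries act on $\ket\tau$ as scalars. Together with Lemma \ref{res} and \eqref{Gam}, this gives two properties.
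\begin{itemize}
\item[(A)] $e^{L\la}\tau\hat\Gamma=F^{(0)}(z)+\la F^{(1)}(z)$, where the $F^{(i)}$ are rational, vanish at $z=0$ and are $O(z^L)$ at infinity. The only poles of $\tau\hat\Gamma$ are at $\mu_j\pm\eta+i\pi k$. Their residues are those of Lemma \ref{res} with the terms in $p$ omitted.
\item[(B)] $\hat\Gamma(\la)+\hat\Gamma(\la-\eta)=r(\la)$ on $\Xi$, where $r(\la)=f(\la-\eta)-\varrho(\la)-\varrho(\la-\eta)$. The function $r$ is of class $\mathcal C$ and tends to zero as $\Re\la\to-\infty$. Its only poles are at $\mu_j+i\pi k$ and $\mu_j+\eta+i\pi k$, with residues $-(c_j+i\pi kc'_j)$ and $c_j+i\pi kc'_j$. These properties determine $r$.
\end{itemize}
The data in (A) and (B) depend on $q$ only through the $c_j$ and $c_j'$, and do so linearly. They also determine $\hat\Gamma$. Indeed, consider the difference of two solutions. Its $F^{(i)}$ belong to $\operatorname{span}(z,\dots,z^L)$. Comparing (B) at $\xi_n$ and $\xi_n+i\pi$, we see that $e^{-L\la}F^{(1)}$ solves \eqref{lin}, so it vanishes by nondegeneracy. Then $e^{-L\la}F^{(0)}$ solves \eqref{lin} and vanishes too.

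For $m=1$ and $y=\la-\mu$, one computes
\[
\bT\sigma^z=\frac{2\sinh^2y}{\sinh(y+\eta)\sinh(y-\eta)}\,\sigma^z .
\]
It follows that $q=\frac12\sigma^z\coth y$ and $q=\frac12\sigma^z(y\coth y-\eta\coth\eta)$ solve \eqref{TQ}. They have $(c,c')=(1,0)$ and $(0,1)$ respectively. Let $\Omega(\la,\mu)$ and $\Omega'(\la,\mu)$ be the corresponding functions $\hat\Gamma$. They are explicit polynomials in the entries of $D_1$ and $D_2$. By uniqueness, for any $m$,
\begin{equation}\label{rec}
\Gamma(\la)=\varrho(\la)+\eta\av{O_1}\varphi(\la)+\sum_{j=1}^m\big(c_j\,\Omega(\la,\mu_j)+c'_j\,\Omega'(\la,\mu_j)\big).
\end{equation}

We now show that \eqref{rec} determines $D_{m+1}$. Let $e_{kl}$ be the matrix units of the space $a$. For generic $\la$, Lemmas \ref{baxter} and \ref{adj}(i) show that it gives $\av\cdot_\la$ on $Oe_{kk}$ and $(\bM O)e_{kk}$ for all $O\in\cE_0$. Hence it gives $\av\cdot_\la$ on $(\bM_{12}O)e_{12}$ and $(\bM_{21}O)e_{21}$.

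The leading coefficients of $\bM_{12}$ and $\bM_{21}$ at infinity are, up to nonzero factors on weight spaces, Chevalley generators of $U_{e^\eta}(sl_2)$ acting on $\cE$. As $e^\eta$ is not a root of unity, these generators map $\cE_0$ onto the adjacent weight spaces. The same is then true of $\bM_{12}$ and $\bM_{21}$ for generic $\la$. All operators of weight zero are therefore covered.

By induction, $D_m[O]$ is a polynomial in the entries of the $D_1(\mu_i)$ and $D_2(\mu_i,\mu_j)$. Its coefficients are meromorphic on $\C^m$ and independent of $L$, $\kappa$, $\xi$ and $\ket\tau$. This identity passes to the limit, so it holds for admissible eigenstates.

Finally, clear the denominators near the origin by a holomorphic function $h\not\equiv0$. Restrict the identity to a line through the origin on which $h$ vanishes to a finite order $k$. Since $D_m$ is holomorphic at the origin, the Taylor coefficient of order $k$ expresses $D_m(0,\dots,0)[O]$ in the required form. \qed

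\section{Generalized eigenstate thermalization}

A \emph{profile} $x$ is a collection of numbers $\mathsf m$ and $x_s(\theta)$, with $s\geq1$ and $\theta\in\mathbb Q$. It is \emph{regular} if no $x_s$ vanishes identically. Consider a sequence of eigenstates with $L\to\infty$ and arbitrary twists. We say that it has profile $x$ if its magnetization tends to $\mathsf m$ and its eigenvalue of each $Q_s(\theta)$ tends to $x_s(\theta)$.

\begin{theorem}\label{main}
Let $\Delta>1$, and let $x$ be the profile of some sequence of admissible eigenstates. If $x$ is regular, there is a translation invariant state $\omega_x$ of the infinite chain such that
\[
\lim_{L\to\infty}\bra{\tau_L}O\ket{\tau_L}=\omega_x(O)
\]
for every local operator $O$ and every sequence of admissible eigenstates with profile $x$.
\end{theorem}

In particular, any mixture of admissible eigenstates whose charges tend to $x$ in probability converges locally to $\omega_x$. This includes the generalized microcanonical ensemble. We call $\omega_x$ the \emph{complete GGE} with charges $x$.

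By Theorem \ref{fact}, Lemma \ref{bounded} and Vitali's theorem, it suffices to prove one statement: $D_1$ and $D_2$ converge for generic imaginary arguments, with limits depending only on $x$. This occupies the rest of the section.

\subsection{Densities of holes}

Consider a sequence with regular profile $x$. Suppose it is eventually $(s,\varepsilon)$-regular. By Proposition \ref{zeros}, the eigenvalue $|T_s|^2X_s$ of $Q_s(\theta)$ is at most $Cn_s/L+o(1)$ in modulus. As $x_s\not\equiv0$, we get $\liminf n_s/L>0$. By induction, Propositions \ref{zeros} and \ref{axis} apply at every fixed level.

Let $\rho_s^L=L^{-1}\sum_h\delta_{\theta_h}$, a $\pi$-periodic measure on $\R$, and put
\[
k(\theta)=K(\tfrac\eta2+i\theta)=\frac{\pi}{\eta\cosh(\pi\theta/\eta)}.
\]
The Fourier transform of $k$ has no zeros. Hence $\rho_s^L$ converges weakly to the unique periodic measure $\rho_s$ with $k*\rho_s=x_s$, and $X_s(\frac\eta2+i\theta)\to x_s(\theta)$ uniformly on $\R$. At level zero, $\rho_0=\sum_{n\in\Z}\delta_{\pi n}$ and we set $x_0=k*\rho_0$. The masses $N_s$ of $\rho_s$ per period satisfy
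\begin{equation}\label{convex}
0<N_s\leq\tfrac12(N_{s-1}+N_{s+1}),\qquad s\geq1.
\end{equation}

\subsection{The linearized functional relations}

We define three families of functions $\delta T_s(u)$. The first is
\[
\delta T_s(u)=\bra\tau\tr\big(2S^z\mathsf M_s(u)\big)\ket\tau .
\]
For the other two, fix $\mu\in i\R$. Let $\partial$ be one of the derivations $\partial^{(1)}=\partial_u$ and $\partial^{(2)}=u\partial_u+\eta\partial_\eta$, and put
\begin{equation}\label{deltaT}
\delta T_s(u)=\frac{\bra\tau\tr\big(M_0(\mu)\,\mathsf M_s(u)\,Z_s(u-\mu)\big)\ket\tau}{\tau(\mu)},\qquad Z_s=(\partial\hat\cL_s)\hat\cL_s^{-1}.
\end{equation}
Here $Z_s$ acts on $V_s$ and on the auxiliary space $0$. In all three cases we set $G_s=\delta T_s/T_s$.

At level zero, $G_0=0$ in the first case and $G_0=(\partial\log b)(u-\mu)$ in the others. The functions $G_s$ are $i\pi$-periodic in the first two cases. In the third, with an obvious notation,
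\begin{equation}\label{quasi}
G_s^{(2)}(u+i\pi)=G_s^{(2)}(u)+i\pi G_s^{(1)}(u).
\end{equation}

\begin{lemma}\label{linT}
The pairs $(T_s,\delta T_s)$ satisfy the linearization of \eqref{Tsys}:
\[
\delta T_s(u+\tfrac\eta2)\,T_s(u-\tfrac\eta2)+T_s(u+\tfrac\eta2)\,\delta T_s(u-\tfrac\eta2)=\delta T_{s+1}(u)\,T_{s-1}(u)+T_{s+1}(u)\,\delta T_{s-1}(u).
\]
\end{lemma}

\begin{proof}
For the first family, apply $\kappa\partial_\kappa$ to the operator form of \eqref{Tsys} and take the expectation value.

Formula \eqref{deltaT} makes sense for any auxiliary space $V$ with a Lax operator $\cL_V$, and both derivations commute with the shifts $u\to u\pm\eta/2$. The result $\delta T_V$ is additive over the diagonal blocks of a triangular Lax operator, and it vanishes for the trivial block.

It also obeys the Leibniz rule. For a tensor product, $Z=Z_V+\cL_VZ_{V'}\cL_V^{-1}$. In the first term the trace over $V'$ acts on $\ket\tau$. In the second, the Yang-Baxter relation moves the line $V$ to the left of $M_0$, where its trace acts on $\bra\tau$.

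Finally, a change of weight basis in $V$ which depends on $\eta$ adds to $Z_V$ a term $\cL_VN\cL_V^{-1}-N$ with $N\in\End V$. Its two parts cancel, as one sees by removing the line $0$ on the right and on the left respectively. The lemma now follows from Proposition \ref{fusion}(a).
\end{proof}

We need a priori bounds. For $\Re u=\eta/2$, the entries of $\partial\cL_s$ are $O((s+1+|u|)e^{s\eta/2})$. On the same line $|\nu_s|\geq ce^{s\eta/2}$ and $\partial\log\nu_s=O(s+1+|u|)$. The monodromy matrices in \eqref{deltaT} are unitary up to normalization, and $|T_1(\mu+\frac\eta2)|\to1$. Thus, in all three cases and for large $L$,
\begin{equation}\label{apriori}
|\delta T_s(u)|\leq C(s+1)^2(1+|u|),\qquad\Re u=\eta/2,
\end{equation}
with $C$ independent of $s$ and $L$.

By \eqref{unit}, the poles of $Z_s(u-\mu)$ lie on the lines $\Re u=-s\eta/2$ and $\Re u=(s/2+1)\eta$. For $s\geq2$ they are outside $\cS$. Proposition \ref{basic} and the Phragm\'en-Lindel\"of principle then give
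\begin{equation}\label{apriori2}
|\delta T_s(u)|\leq C_s(1+|u|),\qquad u\in\cS,\quad s\geq2.
\end{equation}

\begin{proposition}\label{limit}
Every subsequence has a further subsequence along which all the functions $G_s(\frac\eta2+i\theta)$ converge locally uniformly. The limits $g_s$ are continuous and satisfy $|g_s(\theta)|\leq C(s+1)^2(1+|\theta|)$, as well as
\begin{equation}\label{system}
g_s=k*(w_s\rho_s),\qquad w_s=\frac{g_{s+1}+g_{s-1}}{x_{s+1}+x_{s-1}},\qquad s\geq1.
\end{equation}
\end{proposition}

\begin{proof}
Evaluate Lemma \ref{linT} and the derivative of \eqref{Tsys} at $u=\frac\eta2+i\theta_h$, where $i\theta_h$ is a hole of level $s$. Dividing one by the other, we get the exact formula
\[
\Res_{i\theta_h}G_s=\frac1L\,w_s^L(\theta_h),\qquad w^L_s(\theta)=\frac{G_{s+1}+G_{s-1}}{X_{s+1}+X_{s-1}}\Big(\frac\eta2+i\theta\Big).
\]
By \eqref{apriori} and Proposition \ref{zeros}, $w_s^L=O(1+|\theta|)$ uniformly in $L$.

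We show by induction on $s$ that, for $u\in J$,
\begin{equation}\label{Grep}
G_s(u)=\int K(u-i\theta)\,w^L_s(\theta)\,\rho^L_s(d\theta)+O\big(e^{-cL}(1+|u|)\big).
\end{equation}
On the line $\Re v=\frac{3\eta}8$ we have $G_{s-1}=O(1+|v|)$, by the induction hypothesis or by the formula for $G_0$. Lemma \ref{linT} gives
\[
G_s(v+\tfrac\eta2)+G_s(v-\tfrac\eta2)=\frac{T_{s-1}\,(\delta T_{s+1}+T_{s+1}G_{s-1})}{1+Y_s}(v).
\]
This is $O(e^{-cL}(1+|v|))$ on that line, by \eqref{apriori2} and Proposition \ref{zeros}(iii). So \eqref{Grep} follows from \eqref{cauchy}.

The integrals in \eqref{Grep} are locally equicontinuous in $u$. A diagonal argument gives the subsequence, and \eqref{system} is the limit of \eqref{Grep}. The bound on $g_s$ follows from \eqref{apriori}, because $|T_s|\to1$ on the line.
\end{proof}

Up to a change of unknowns, \eqref{system} is the system that was obtained from the string hypothesis in \cite{MP}.

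\subsection{A Liouville theorem}

\begin{proposition}\label{liou}
Let $g_s$ be continuous $\pi$-periodic solutions of \eqref{system} with $g_0=0$. Suppose that $\sup|g_s|$ grows at most polynomially in $s$. If $g_1(0)=0$, then $g_s=0$ for all $s$.
\end{proposition}

\begin{proof}
We work on the circle $\R/\pi\Z$, where the periodized kernel satisfies $0<k_-\leq k\leq k_+$. Set $w_0=0$ and, for $s\geq0$,
\[
dc_s=k(\theta-\theta')\rho_s(d\theta)\rho_{s+1}(d\theta'),\qquad\nabla_s=w_{s+1}(\theta')-w_s(\theta).
\]
Since $x_s=k*\rho_s$, the system \eqref{system} says that $w$ is harmonic:
\begin{equation}\label{harm}
\sum_\pm\int k(\theta-\theta')\big(w_s(\theta)-w_{s\pm1}(\theta')\big)\rho_{s\pm1}(d\theta')=0,\qquad s\geq1.
\end{equation}
Integrating \eqref{harm} against $\rho_s$ shows that the flux $\int\nabla_s\,dc_s$ does not depend on $s$. At $s=0$ it equals $g_1(0)$, so it vanishes.

Put $e_s=\int|\nabla_s|^2dc_s$ and $I_n=\sum_{s<n}e_s$. Multiply \eqref{harm} by $\bar w_s(\theta)$, integrate against $\rho_s$ and sum over $1\leq s\leq n$. Because the flux vanishes, we obtain for any constant $a$
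\[
I_n=\int\overline{(w_n(\theta)-a)}\;\nabla_n\,dc_n .
\]
Let $a$ be the mean of $w_{n+1}$ with respect to $\rho_{n+1}$. Jensen's inequality gives $\int|w_n-a|^2dc_n\leq(k_+/k_-)e_n$. Hence
\[
I_n\leq(k_+/k_-)^{1/2}(I_{n+1}-I_n).
\]
So either all the $I_n$ vanish or they grow exponentially.

On the other hand, $\sup|w_s|\leq Cs^j/(N_{s+1}+N_{s-1})$ for some $j$. Also
\[
e_s\leq2k_+N_sN_{s+1}\big(\sup|w_s|^2+\sup|w_{s+1}|^2\big).
\]
By \eqref{convex}, $N_sN_{s+1}$ is bounded by $(N_{s+1}+N_{s-1})^2$ and by $(N_s+N_{s+2})^2$. Thus $e_s$ grows at most polynomially, and therefore all the $e_s$ vanish. Starting from $w_0=0$, we get $w_s=0$ almost everywhere with respect to $\rho_s$. Hence $g_s=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We compare two subsequential limits in Proposition \ref{limit}, taken along any sequences with profile $x$. Their difference solves \eqref{system} with $g_0=0$.

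For the first family, $G_1(\la+\frac\eta2)=\varphi(\la)$, and $\varphi(0)$ is the magnetization. So $g_1(0)=\mathsf m$. By Proposition \ref{liou}, $\varphi$ converges on $i\R$ to a limit depending only on $x$.

For the other two families, put $Z^{(j)}(y)=Z_1(y+\frac\eta2)$ with $\partial=\partial^{(j)}$. Then
\[
G_1^{(j)}(\la+\tfrac\eta2)=A_j(\la,\mu):=D_2(\mu,\la)[Z^{(j)}(\la-\mu)].
\]
The operators $Z^{(j)}$ commute with $R$ and with the permutation. By \eqref{unit}, $Z^{(1)}$ is even in $y$ and $Z^{(2)}$ is odd. So \eqref{RTT} gives
\begin{equation}\label{sym}
A_1(\la,\mu)=A_1(\mu,\la),\qquad A_2(\la,\mu)=-A_2(\mu,\la).
\end{equation}

Take first $\mu=0$. We have $A_1(0,0)=X_1(\eta/2)$, since both sides are the same affine function of the energy per site. This tends to $x_1(0)$. By Proposition \ref{liou}, the two limits of $G_s^{(1)}$ agree for all $s$. By \eqref{quasi}, the difference of the two limits of $G^{(2)}_s$ is then periodic. As $A_2(0,0)=0$, it vanishes as well.

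Now take any $\mu\in i\R$. By \eqref{sym} and the case just treated, the limits of $A_j(0,\mu)=\pm A_j(\mu,0)$ depend only on $x$. The same argument then shows that $A_1$ and $A_2$ converge on $(i\R)^2$ to limits depending only on $x$.

It remains to see that these functions determine $D_2$. The operators of weight zero on $\C^2\otimes\C^2$ form a six-dimensional space. Its part that is even under spin reversal is spanned by $1$, $Z^{(1)}$ and $Z^{(2)}$ for generic $y$. Indeed, the two ratios $(\sinh y\pm\sinh\eta)/\sinh(y+\eta)$ of eigenvalues of $R$ are generically local coordinates in $(y,\eta)$. The odd part is spanned by $\sigma^z_0$, $\sigma^z_a$ and $R\sigma^z_0R^{-1}$. By Lemma \ref{adj}(i), the values of $D_2$ on these are $\varphi(\mu)$, $\varphi(\la)$ and $\varphi(\mu)$.

Thus $D_1$ and $D_2$ converge as required. The limit $\omega_x$ is translation invariant because eigenstates are eigenvectors of the shift $\cT(0)$. \qed

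\section{Quenches from product states}

Let $\psi$ be a unit vector of $(\C^2)^{\otimes p}$. Put $\Psi_L=\psi^{\otimes\ell}\otimes\psi'$, where $\ell=\lfloor L/p\rfloor$ and $\psi'$ is any unit vector on the remaining sites. The N\'eel, tilted N\'eel and dimer states correspond to $p=2$.

\begin{theorem}\label{quench}
Let $\Delta>1$ and let the twists be arbitrary. The expectation values of the charges in $\Psi_L$ converge to a regular profile $x$ which depends only on $\psi$. For any orthonormal bases of admissible eigenstates and any local operator $O$,
\[
\lim_{L\to\infty}\sum_\tau|\av{\tau|\Psi_L}|^2\,\bra\tau O\ket\tau=\omega_x(O).
\]
\end{theorem}

\begin{proof}
We regard $|\av{\tau|\Psi_L}|^2$ as a probability distribution. The magnetization converges in probability by the law of large numbers. We prove by induction on $s$ that $Q_s(\theta)$ converges in probability to a constant $x_s(\theta)$, with $x_s\not\equiv0$. By the induction hypothesis and the argument of Section 5.1, there is $\varepsilon>0$ such that the eigenstate is $(s,\varepsilon)$-regular with probability tending to one.

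We use the two-row computation of \cite{FE,Ili}. Fix $u=\frac\eta2+i\theta$, and put $\mathsf N=\hat\cL_{s,p}\cdots\hat\cL_{s,1}$. Define a linear map on $\End V_s$ by
\[
\Phi_{u,v}(B)=\bra\psi\mathsf N(u)^\dagger B\,\mathsf N(v)\ket\psi .
\]
Then
\begin{equation}\label{channel}
\bra{\Psi_L}\mathsf T_s(u)^\dagger\mathsf T_s(v)\ket{\Psi_L}=\operatorname{Tr}\big(\Phi_{u,v}^\ell\,\Phi'\big),
\end{equation}
where the bounded map $\Phi'$ accounts for $\psi'$ and the twist. By unitarity, $\Phi_{u,u}(1)=1$ and $\Phi'(1)=1+O(|v-u|)$.

Take first $v=u$, $L=p\ell$ and $\kappa=1$. The left side of \eqref{channel} tends to one, by Propositions \ref{basic} and \ref{zeros}(i). So $\operatorname{Tr}\Phi_{u,u}^\ell\to1$. It follows that $1$ is a simple eigenvalue of $\Phi_{u,u}$ and that all the others have smaller modulus.

Write the leading eigenvalue of $\Phi_{u,v}$ as $1+p\,x_s(\theta)(v-u)+O(|v-u|^2)$. This defines an analytic function $x_s$. For $v=u+i\zeta/L$ with $\zeta$ real, \eqref{channel} tends to $e^{i\zeta x_s(\theta)}$, for any lengths and twists. On the regular event, Proposition \ref{zeros} gives
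\[
\overline{T_s(u)}\,T_s(v)=e^{i\zeta X_s(u)}+o(1),
\]
where $X_s(u)$ is bounded and real up to $o(1)$. By L\'evy's continuity theorem, $X_s(u)$ tends to $x_s(\theta)$ in probability. So does $Q_s(\theta)$, and since it is bounded, its expectation value converges too.

Without the normalization $\nu_s$, the matrix elements of $\Phi_{u,v}$ are rational in $e^u$ and $e^v$. First order perturbation theory therefore shows that $x_s+\nu_s'/\nu_s$ is rational in $e^u$. Expanding $1/\cosh k\eta$ in \eqref{nu}, we see that $\nu_s'/\nu_s$ has infinitely many poles with distinct real parts. Hence $x_s\not\equiv0$, which completes the induction.

All the charges now converge to $x$ in probability, so some sequence of admissible eigenstates has profile $x$. Let $\epsilon>0$. There are finitely many charges and a $\delta>0$ with the following property: for large $L$, every admissible eigenstate in which these charges are within $\delta$ of $x$ satisfies $|\bra\tau O\ket\tau-\omega_x(O)|<\epsilon$. Otherwise a diagonal sequence would contradict Theorem \ref{main}. The total weight of the other eigenstates tends to zero, and the theorem follows.
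\end{proof}

When the energy levels in each spin sector are simple, the diagonal ensemble is the time average under $H$ itself. Proposition \ref{simple} thus gives the following unconditional statement about the dynamics.

\begin{corollary}\label{time}
Let $\Delta>1$. For all but countably many twists $\kappa$, for every $\psi$ and every local operator $O$ commuting with the total spin $\sum_n\sigma^z_n$,
\[
\lim_{\substack{L\to\infty\\L\ \mathrm{prime}}}\ \lim_{t\to\infty}\frac1t\int_0^t\bra{\Psi_L}e^{iHt'}Oe^{-iHt'}\ket{\Psi_L}\,dt'=\omega_x(O).
\]
\end{corollary}

\section*{Conclusion and outlook}

We have shown that, for $\Delta>1$, a regular profile of the charges fixes all local expectation values of individual admissible eigenstates. As a consequence, the diagonal ensemble of every periodic product state converges to the complete GGE. The limit can be computed from the initial state through the linear system \eqref{system} and the recursion \eqref{rec}.

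Several questions remain open. We identify the diagonal ensemble with the time average under $H$ alone only for prime lengths and generic twists. Other cases require control of the accidental degeneracies of $H$. We do not treat the opposite order of limits, in which $L\to\infty$ comes before $t\to\infty$. Profiles that are not regular, such as that of the antiferromagnetic ground state, are not covered. Finally, for $\Delta\leq1$ the zeros no longer live on a compact circle, and the estimates of Sections 3 and 5 would have to be replaced.

\appendix
\section{Simplicity of the spectrum for a generic twist}

\begin{proposition}\label{simple}
Let $\xi=0$ and fix $L$. For all but finitely many $\kappa$, the family $\cT(\la)$ has simple spectrum in each spin sector. If $L$ is prime, the same holds for $H$.
\end{proposition}

\begin{proof}
Discriminants are Laurent polynomials in $\kappa$, so it suffices to find one complex twist with the required property. Consider the sector with $n$ down spins, $0<n<L$, and regard these spins as particles.

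Put $\kappa=\gamma^L$. A diagonal similarity transformation turns $\cT(\la)$ into $\tr_a\prod_j(\gamma^{\sigma^z_a}R_{aj}(\la))$. In this form each horizontal edge that carries a particle has relative weight $\gamma^{-2}$. Set $\sinh\la=y\gamma^{-2}\sinh\eta$ and let $\gamma\to\infty$. At leading order, each particle either stays in place, with weight $y$, or moves by one site, with weight $1$, and no two particles may end on the same site.

Hence $\gamma^{2n-L}\cT(\la)/\sinh^L\eta$ tends to the exterior power $\bigwedge^n(y+\mathsf U)$, where $\mathsf U$ is the shift with $\mathsf U^L=(-1)^{n-1}$. The eigenvalues of the limit are $\prod_{\zeta\in I}(y+\zeta)$, where $I$ runs over the $n$-element sets of roots of $\zeta^L=(-1)^{n-1}$. They are distinct for generic $y$, which proves the first claim.

Taking the logarithmic derivative at $y=0$, we see that the eigenvalues of $H/(2\gamma^2)$ tend to $\sum_{\zeta\in I}\zeta^{-1}$. For prime $L$, the only rational linear relation between the $L$-th roots of unity is that their sum vanishes. Different sets of the same size therefore have different sums, which proves the second claim.
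\end{proof}

\end{document}
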